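\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\bs}{\mathsf{b}}
\newcommand{\ws}{\mathsf{w}}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\title{The octahedron recurrence, the dSKP equation and Miquel dynamics: the KP-II limit}
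\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the octahedron recurrence (dKP equation) converges to the KP-II equation. The same holds for the star-ratios of its Schwarzian form (dSKP equation), and thus for Miquel dynamics of circle patterns. More precisely, a superposition of long waves, travelling in arbitrary distinct directions, evolves as a sum of decoupled KP-II solutions. The initial profiles are arbitrary real $L^2$ functions, of any size. The convergence is strong, and uniform on every bounded interval of macroscopic time. The proof uses the dimer model in two ways. First, an average of cumulant generating functions over the liquid Gibbs measures gives a coercive conserved energy. Second, the Aztec diamond formula makes the logarithm of the solution a convex function of the initial data, and this turns the energy bound into a stability estimate that is uniform in the mesh.
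\end{abstract}

\textbf{Keywords:} discrete integrable systems, octahedron recurrence, dSKP equation, Miquel dynamics, dimer model, KP-II equation, continuum limit.

\textbf{MSC classes:} 37K10, 39A36, 35Q53, 82B20.

\section{Introduction}

Fix $\lambda,\mu>0$ with $\lambda+\mu=1$, and let $\calL=\{(i,j,k)\in\Z^3: i+j+k\in2\Z\}$. A function $T:\calL\to(0,\infty)$ satisfies the \emph{octahedron recurrence}, or \emph{dKP equation} \cite{Hirota,Miwa}, if
\begin{equation}\label{eq:dkp}
T_{e_3}T_{-e_3}=\lambda\,T_{e_1}T_{-e_1}+\mu\,T_{e_2}T_{-e_2}
\end{equation}
at every $p\in\Z^3\setminus\calL$, where $T_{\pm e_a}(p)=T(p\pm e_a)$. The Schwarzian form of \eqref{eq:dkp} is the \emph{dSKP equation} for $x:\calL\to\C$,
\begin{equation}\label{eq:dskp}
\frac{(x_{-e_3}-x_{e_2})(x_{-e_1}-x_{e_3})(x_{-e_2}-x_{e_1})}{(x_{e_2}-x_{-e_1})(x_{e_3}-x_{-e_2})(x_{e_1}-x_{-e_3})}=-1 .
\end{equation}
In both cases $k$ plays the role of time, and the layers $k=0,1$ are the initial data. Speyer \cite{Speyer} solved \eqref{eq:dkp} by dimers on the Aztec diamond. Affolter, de Tili\`ere and Melotti \cite{AdTM1,AdTM2} did the same for \eqref{eq:dskp}, and deduced the solution of nine geometric systems. The one with two-dimensional initial data is \emph{Miquel dynamics}, where $x$ records the centers of a circle pattern \cite{Affolter,KLRR}.

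The two equations owe their names to formal expansions, which produce the Kadomtsev--Petviashvili (KP) equation and its Schwarzian version. The purpose of this paper is to prove that the \emph{solutions} of the lattice Cauchy problem converge to solutions of KP-II, for all profiles in $L^2$ and for all macroscopic times.

Equations \eqref{eq:dkp} and \eqref{eq:dskp} can be treated together. On $\Z^3\setminus\calL$, set
\begin{equation}\label{eq:Y}
Y=\frac{\lambda T_{e_1}T_{-e_1}}{\mu T_{e_2}T_{-e_2}},\qquad\text{respectively}\qquad
Y=-\frac{(x_{e_3}-x_{e_2})(x_{e_3}-x_{-e_2})}{(x_{e_3}-x_{e_1})(x_{e_3}-x_{-e_1})}.
\end{equation}
The second expression is called the \emph{star-ratio} of $x$. The value $Y\equiv\lambda/\mu$ corresponds to $T\equiv1$, and to the circle pattern of a rectangular grid. Assume that $Y>0$, write $Y=\frac\lambda\mu e^{y}$, and let $y_k=y(\cdot,\cdot,k)$. In both cases $y$ satisfies the \emph{Y-system} (Lemma~\ref{lem:Y})
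\begin{equation}\label{eq:y}
y_{k+1}+y_{k-1}=Ay_k+D\,N(y_k),\qquad N(y)=\log\bigl(\lambda e^{\mu y}+\mu e^{-\lambda y}\bigr),
\end{equation}
where
\[
Af=\lambda(f_{e_1}+f_{-e_1})+\mu(f_{e_2}+f_{-e_2}),\qquad Df=f_{e_1}+f_{-e_1}-f_{e_2}-f_{-e_2}.
\]
It is convenient to consider \eqref{eq:y} on all of $\Z^3$, where it consists of two independent copies, one for each parity. We measure pairs of real functions on $\Z^2$ in the \emph{energy norm}
\[
\|(y_0,y_1)\|_E^2=\bigl\langle y_1+y_0,(2+A)^{-1}(y_1+y_0)\bigr\rangle+\bigl\langle y_1-y_0,(2-A)^{-1}(y_1-y_0)\bigr\rangle .
\]
It dominates the $\ell^2$ norms of $y_0$ and $y_1$, and the two copies are orthogonal for it.

Let us now define long waves. For an angle $\alpha\in\R/2\pi\Z$, let
\[
n_\alpha=\Bigl(\frac{\cos\alpha}{\sqrt\lambda},\frac{\sin\alpha}{\sqrt\mu}\Bigr),\qquad
n'_\alpha=\Bigl(-\frac{\sin\alpha}{\sqrt\lambda},\frac{\cos\alpha}{\sqrt\mu}\Bigr),\qquad
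\kappa_\alpha=\frac{\cos^2\alpha}\lambda-\frac{\sin^2\alpha}\mu .
\]
Let $\eps>0$, and let $P_\eps$ be the Fourier projection of $L^2(\R^2)$ onto $[-\eps^{-1/2},\eps^{-1/2}]^2$; it serves only to make point values meaningful. The \emph{long wave with profile $f\in L^2(\R^2)$ and direction $\alpha$}, at time $k$, is
\[
S_\alpha^kf(m)=\eps^2\,(P_\eps f)\bigl(\eps(n_\alpha\cdot m-k),\ \eps^2\,n'_\alpha\cdot m\bigr),\qquad m\in\Z^2 .
\]
Its profile will evolve by the KP-II equation
\begin{equation}\label{eq:kp}
\calR_\alpha(u):=\partial_tu+\frac{\lambda\mu\kappa_\alpha^2}{24}\,\partial_1^3u+\frac12\,\partial_1^{-1}\partial_2^2u+\frac{\lambda\mu\kappa_\alpha}4\,\partial_1(u^2)=0,
\end{equation}
which is globally well posed in $L^2(\R^2)$ \cite{Bourgain}. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $\alpha_1,\dots,\alpha_L$ be distinct angles. For each $\ell$, let $u^\ell$ be the solution of $\calR_{\alpha_\ell}(u^\ell)=0$ with an arbitrary real initial value $u^\ell(0)\in L^2(\R^2)$. Set
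\[
W^\eps_k=\sum_{\ell=1}^L\Bigl(S^k_{\alpha_\ell}u^\ell(\eps^3k),\ S^{k+1}_{\alpha_\ell}u^\ell(\eps^3k)\Bigr).
\]
Let $y^\eps$ be solutions of \eqref{eq:y} such that $\|(y^\eps_0,y^\eps_1)-W^\eps_0\|_E=o(\sqrt\eps)$ as $\eps\to0$. Then, for every $\tau>0$,
\[
\max_{0\le k\le\tau\eps^{-3}}\bigl\|(y^\eps_k,y^\eps_{k+1})-W^\eps_k\bigr\|_E=o(\sqrt\eps).
\]
\end{theorem}

We have $\|W_k^\eps\|_E^2=2\sqrt{\lambda\mu}\,\eps\sum_\ell\|u^\ell(0)\|_{L^2}^2+o(\eps)$, so the \emph{relative} error tends to $0$. Opposite directions are allowed. To apply the theorem to a single copy, one takes the data of the other copy from $W_0^\eps$. This gives:

\begin{corollary}
Consider solutions of the octahedron recurrence, of the dSKP equation, or of Miquel dynamics. Suppose that the quantities \eqref{eq:Y} are positive on the two initial layers, and satisfy the hypothesis of Theorem~\ref{thm:main} on $\Z^3\setminus\calL$. Then they satisfy its conclusion on $\Z^3\setminus\calL$.
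\end{corollary}

At time $k$, the wave of direction $\alpha$ is centered at $k(\sqrt\lambda\cos\alpha,\sqrt\mu\sin\alpha)$, which is a point of the arctic ellipse of the Aztec diamond of size $k$. The four directions with $\kappa_\alpha=0$, for which \eqref{eq:kp} is linear, are those where the ellipse touches the boundary. Thus Theorem~\ref{thm:main} also describes large Aztec diamond partition functions, when their weights are perturbed along the arctic curve.

The difficulty is to control $\eps^{-3}$ iterations of a nonlinear map that loses a derivative in the limit, with no smoothness to spare. We do this by two results about \eqref{eq:y}. The first one replaces the Hamiltonian of a mechanical lattice.

\begin{theorem}\label{thm:energy}
For every $\delta>0$ there is $\eta>0$ such that every solution of \eqref{eq:y} with $\|(y_0,y_1)\|_E\le\eta$ satisfies, for all $k\ge0$,
\[
(1-\delta)\|(y_0,y_1)\|_E\le\|(y_k,y_{k+1})\|_E\le(1+\delta)\|(y_0,y_1)\|_E .
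\]
\end{theorem}

The smallness is no restriction on the profiles, since long waves have norm $O(\sqrt\eps)$. The second result is a Lipschitz estimate, whose constant is polynomial in the macroscopic time. Denote by $(s,r)$ the Fourier variables on $\R^2$, and by $\calS$ the set of real functions $f$ with $\hat f\in C_c^\infty(\{s\ne0\})$.

\begin{theorem}\label{thm:stab}
There is $\eta_1>0$ with the following property. Let $f\in\calS$ and let $\alpha$ be an angle. There are $C,\eps_0>0$ such that, for any two solutions $y,y'$ of \eqref{eq:y} whose initial energy norms are at most $\rho\le\eta_1$,
\[
\bigl|\langle S_\alpha^jf,\ y_k-y'_k\rangle\bigr|\le C\bigl(\sqrt\eps+\tau(1+\tau)\rho\bigr)\,\|(y_0,y_1)-(y'_0,y'_1)\|_E
\]
for all $\eps\le\eps_0$, $\tau\ge0$, $0\le k\le\tau\eps^{-3}$ and $j\in\Z$.
\end{theorem}

The reason for Theorem~\ref{thm:stab} is that $\log T$ is a convex function of the initial values of $\log T$, and that a bounded convex function is Lipschitz. No Gronwall argument and no bilinear estimate on the lattice is needed.

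Let us compare with earlier work. We know of no previous convergence theorem to KP-II for the Cauchy problem of \eqref{eq:dkp} or \eqref{eq:dskp}. The approximation theorems of discrete differential geometry, such as \cite{BMS}, concern smooth data and limits with no dispersion. For two-dimensional Fermi--Pasta--Ulam lattices, the KP-II approximation is justified in \cite{GP,HP,PS}, for very smooth profiles. Limits with $L^2$ profiles on arbitrary time intervals were obtained in one space dimension: by Killip, Ouyang, Vi\c{s}an and Wu \cite{KOVW} for the Ablowitz--Ladik lattice, and by Koch and Liu \cite{KL} for the Toda and Fermi--Pasta--Ulam chains.

The closest work in spirit is that of Quastel and Rodriguez \cite{QR}. They represent KP-II solutions, including those with $L^2$ data, by an expectation over the Airy line ensemble. This is the continuum counterpart of Speyer's formula, and it displays the same convexity. For smooth compactly supported data, they also derive KP-II from a Toda equation for Brownian bridges. We do not use their results. The idea of extracting a coercive conserved quantity from the quadratic term of a perturbation determinant is borrowed from Killip, Vi\c{s}an and Zhang \cite{KVZ}; the invariance of our determinants comes from urban renewal \cite{Propp,GK}.

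We end with three questions that we leave open. First, our theorem concerns the star-ratios of $x$; we do not prove that $x$ itself converges to a solution of the Schwarzian KP equation. Second, the Devron singularities of \cite{AdTM2} require periodic data, whereas we work on the whole plane. Third, one would like to treat profiles below $L^2$, down to the scaling-critical regularity of KP-II.

\subsection*{Outline of the paper}
Section~\ref{sec:prereq} collects prerequisites. Theorem~\ref{thm:energy} is proved in Section~\ref{sec:energy}, Theorem~\ref{thm:stab} in Section~\ref{sec:stab}, and Theorem~\ref{thm:main} in Section~\ref{sec:limit}.

\section{Prerequisites}\label{sec:prereq}

Norms without subscript are $\ell^2$ or $L^2$ norms. Constants $C$ may depend on $\lambda$ and on the angles.

\subsection{The Y-system}

In terms of $\varphi=\log T$, Equation~\eqref{eq:dkp} reads
\begin{equation}\label{eq:phi}
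\varphi_{k+1}+\varphi_{k-1}=A\varphi_k+N(D\varphi_k).
\end{equation}
Note that $N''\in(0,\frac14]$ and $|N'|\le1$, and that
\begin{equation}\label{eq:N}
0\le N(y)\le y^2/8,\qquad N(y)=\tfrac{\lambda\mu}2y^2+O(|y|^3).
\end{equation}
For dSKP we assume that the values of $x$ at adjacent points of $\calL$ are distinct. The next lemma is known \cite{Affolter,KLRR}; we include the proof to fix conventions.

\begin{lemma}\label{lem:Y}
Both quantities in \eqref{eq:Y} satisfy
\[
Y_{e_3}Y_{-e_3}=\frac{(1+Y_{e_1})(1+Y_{-e_1})}{(1+Y_{e_2}^{-1})(1+Y_{-e_2}^{-1})}.
\]
This relation preserves positivity, and for positive $Y$ it is equivalent to \eqref{eq:y}.
\end{lemma}

\begin{proof}
The equivalence follows from $\log(1+Y)=\lambda y+N(y)-\log\mu$. In the first case $y=D\varphi$, and we apply $D$ to \eqref{eq:phi}. In the second case, let $q_a(X)=(X-x_{e_a})(X-x_{-e_a})$. Equation~\eqref{eq:dskp} says that the three pairs of roots are in involution, that is, that $q_1,q_2,q_3$ are linearly dependent. Hence $(1+Y)q_3=Yq_1+q_2$, and
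\[
Y=-\frac{q_2}{q_1}(x_{\pm e_3}),\qquad 1+Y=\frac{q_2}{q_3}(x_{\pm e_1}),\qquad 1+Y^{-1}=\frac{q_1}{q_3}(x_{\pm e_2}).
\]
For $p\in\calL$ let $B_{ab}=\prod_{\pm,\pm}(x(p)-x(p\pm e_a\pm e_b))$. Both sides of the claim at $p$ equal $B_{23}/B_{13}$.
\end{proof}

We use two classical results.

\begin{theorem}[\cite{RR,Speyer}]\label{thm:speyer}
For $k\ge0$, the solution $T(i,j,k)$ of \eqref{eq:dkp} is a Laurent polynomial with positive coefficients in the values of $T$ at heights $0$ and $1$.
\end{theorem}

\begin{theorem}[\cite{Bourgain}, see also \cite{Hadac}]\label{thm:bourgain}
Equation~\eqref{eq:kp} is globally well posed for real data in $L^2(\R^2)$. The solution belongs to $C(\R;L^2)$, has constant $L^2$ norm, and depends continuously on $u(0)$, uniformly on bounded time intervals. If $u(0)\in H^2$, then $u\in C(\R;H^2)$.
\end{theorem}

Indeed, \eqref{eq:kp} is the standard KP-II equation up to scaling if $\kappa_\alpha\neq0$, and a unitary linear flow otherwise.

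\subsection{Change of coordinates}

Write $\hat f(\theta)=\sum_mf(m)e^{-\ii\theta\cdot m}$, and identify a function of $\theta$ with the corresponding Fourier multiplier. Then $A=2c$ and $D=d$, where
\[
c=\cos\omega=\lambda\cos\theta_1+\mu\cos\theta_2,\quad\omega\in[0,\pi],\qquad d=2\cos\theta_1-2\cos\theta_2 .
\]
We have $|d|\le C(1\pm c)$, hence $|d|\le C\sin^2\omega$. Therefore $M:=d/\sin\omega$ satisfies $|M|\le C\min(1,|\theta|)$. The \emph{state} of a pair of real functions is
\[
z=\calZ(y_0,y_1):=y_0+\ii\,\frac{y_1-c\,y_0}{\sin\omega}=\frac{\ii}{\sin\omega}\bigl(y_1-e^{\ii\omega}y_0\bigr).
\]
The multipliers $c$ and $\sin\omega$ are real and even, so $y_0=\RE z$ and $y_1=\RE(e^{-\ii\omega}z)$. By Plancherel's theorem $\|z\|=\|(y_0,y_1)\|_E$, and $\calZ$ identifies the pairs of finite energy with $\ell^2(\Z^2;\C)$. Since $c$ exchanges the two sublattices and $\sin\omega$ preserves them, the two copies are orthogonal. For any three functions,
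\begin{equation}\label{eq:three}
\calZ(y_1,y_2)-e^{-\ii\omega}\calZ(y_0,y_1)=\frac{\ii}{\sin\omega}(y_2+y_0-Ay_1).
\end{equation}
Thus \eqref{eq:y} becomes $z_{k+1}=\Phi(z_k)$ for $z_k=\calZ(y_k,y_{k+1})$, where
\begin{equation}\label{eq:Phi}
\Phi(z)=e^{-\ii\omega}z+\ii\,M\,N\bigl(\RE(e^{-\ii\omega}z)\bigr).
\end{equation}
The map $\Phi$ is continuous on $\ell^2$, and $\|\Phi(z)\|\le\|z\|+C\|z\|^2$.

We call a state \emph{finite} if it equals $\calZ(D\varphi_0,D\varphi_1)=\ii M(\varphi_1-e^{\ii\omega}\varphi_0)$ for finitely supported real $\varphi_0,\varphi_1$. Finite states are preserved by $\Phi$. They are dense, because their closure contains every state whose spectrum avoids a neighborhood of the null set $\{d=0\}$.

\subsection{Long waves}

On $S^k_\alpha f$, a lattice multiplier acts as a multiplier on $\hat f(s,r)$, through the substitution
\[
\theta=\eps s\,n_\alpha+\eps^2r\,n'_\alpha,\qquad\text{for which}\qquad\lambda\theta_1^2+\mu\theta_2^2=\eps^2s^2+\eps^4r^2 .
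\]
Moreover $S_\alpha^{k+1}f=S_\alpha^k(e^{-\ii\eps s}f)$. On compact subsets of $\{s\ne0\}$ we have $\omega=\eps|s|+O(\eps^3)$. Let $\Pi_+$ be the Fourier projection onto $\{s>0\}$.

\begin{lemma}\label{lem:waves}
The following hold as $\eps\to0$, uniformly in $k\in\Z$, and for $f,f'$ in a compact set of real functions of $L^2(\R^2)$.
\begin{enumerate}
\item[(a)] $\|S_\alpha^kf\|^2=\sqrt{\lambda\mu}\,\eps\|P_\eps f\|^2$; this also holds for complex $f$.
\item[(b)] $\calZ(S_\alpha^kf,S_\alpha^{k+1}f)$ has norm at most $C\sqrt\eps\|f\|$, and equals $2S_\alpha^k\Pi_+f+o(\sqrt\eps)$.
\item[(c)] $e^{-\ii l\omega}S_\alpha^k\Pi_+f=S_\alpha^{k+l}\Pi_+f+o(\sqrt\eps)$, uniformly for $0\le l\le1/\eps$.
\item[(d)] $\langle S_\alpha^k\Pi_+f,S_{\alpha'}^k\Pi_+f'\rangle=o(\eps)$ if $\alpha\ne\alpha'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (a) is Plancherel's theorem, as $\det(n_\alpha,n'_\alpha)=(\lambda\mu)^{-1/2}$. In (b) the multiplier is $\ii(e^{-\ii\eps s}-e^{\ii\omega})/\sin\omega$. It is bounded on the range of $P_\eps$, where $\theta$ is small and $\eps|s|\le C\omega$. By these bounds, it suffices to prove the other claims for $f,f'\in\calS$, which is dense. Then (b) and (c) follow from $\omega=\eps|s|+O(\eps^3)$. In (d) the two spectra lie in narrow cones around different half-lines, so they are disjoint for small $\eps$.
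\end{proof}

\section{Energy}\label{sec:energy}

Until the last paragraph of this section, $\varphi$ is a solution of \eqref{eq:phi} that vanishes outside $\calL$ and has finitely supported layers, and $z=\calZ(D\varphi_0,D\varphi_1)$.

\subsection{Gibbs measures}

Consider the vectors
\[
\beta_1=\tfrac12(1,1,1),\quad\beta_2=\tfrac12(1,-1,-1),\quad\beta_3=\tfrac12(-1,-1,1),\quad\beta_4=\tfrac12(-1,1,-1),
\]
with indices modulo $4$. We draw a square lattice at height $\frac12$, whose faces are the points of $\calL$ at heights $0$ and $1$. Its black vertices lie in $\calL+\beta_1$ and its white vertices in $\calL-\beta_1$. A face $p$ at height $0$ has black corners $p+\beta_1,p+\beta_3$ and white corners $p-\beta_2,p-\beta_4$. A face $p$ at height $1$ has black corners $p+\beta_2,p+\beta_4$ and white corners $p-\beta_1,p-\beta_3$. An edge $e=\bs\ws$ has \emph{type} $\ell$ if $\bs-\ws=\beta_\ell+\beta_{\ell+1}$. Every face has one edge of each type.

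Let $(a_1,a_2,a_3,a_4)=(-1/b,-b,b,1/b)$, where $b\in(0,1)$ is chosen so that
\[
(a_2-a_1)(a_4-a_3)=\lambda\Lambda,\qquad(a_3-a_2)(a_4-a_1)=\mu\Lambda,\qquad\Lambda:=(a_3-a_1)(a_4-a_2).
\]
Then $\sqrt{\lambda\mu}=2(1/b-b)/\Lambda$. For an edge of type $\ell$, set $K(e)=a_{\ell+1}-a_\ell$; the signs satisfy Kasteleyn's condition. Write a black vertex as $\sum q_\ell\beta_\ell$, and a white vertex as $-\sum q_\ell\beta_\ell$, with integers $q_\ell$ of sum $1$. In both cases attach to the vertex the function $F(\zeta)=\prod_\ell(\zeta-a_\ell)^{-q_\ell}$.

For $\zeta$ in the upper half-plane $\HH$, let $h=\IM\zeta$ and $\vartheta_\ell=\arg(\zeta-a_\ell)\in(0,\pi)$. Let $\gamma_\ell=\vartheta_{\ell+1}-\vartheta_\ell$ for $\ell\le3$, and $\gamma_4=\pi+\vartheta_1-\vartheta_4$. The area of the triangle $\zeta,a_\ell,a_{\ell'}$ gives
\begin{equation}\label{eq:sine}
|\sin(\vartheta_\ell-\vartheta_{\ell'})|=\frac{|a_\ell-a_{\ell'}|\,h}{|\zeta-a_\ell|\,|\zeta-a_{\ell'}|}.
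\end{equation}
Thus the weights $|K(e)F_\bs(\zeta)F_\ws(\zeta)|=\sin\gamma_\ell/h$ depend only on the type of $e$. After multiplication by a common constant, they become weights $k_1,\dots,k_4$ with $k_1k_3=\lambda$ and $k_2k_4=\mu$.

\begin{theorem}[\cite{CKP,KOS,Kenyon,BCdT}]\label{thm:gibbs}
The Boltzmann measures of these weights on large tori converge, along a subsequence, to a measure $\PP_\zeta$ on dimer configurations. An edge of type $\ell$ has probability $\gamma_\ell/\pi$. For distinct edges $e_i=\bs_i\ws_i$,
\[
\PP_\zeta(e_1,\dots,e_n)=\prod_iK(e_i)\,\det\bigl[K_\zeta^{-1}(\bs_i,\ws_j)\bigr],\qquad
K_\zeta^{-1}(\bs,\ws)=\frac1{2\pi\ii}\int_{\bar\zeta}^{\zeta}F_\bs(\zeta')F_\ws(\zeta')\,\dd\zeta' .
\]
The path crosses $\R\cup\{\infty\}$ once, at a point that can be chosen independently of $\zeta$. Locally uniformly in $\zeta$,
\begin{equation}\label{eq:decay}
|K_\zeta^{-1}(\bs,\ws)|\le C\,\frac{|F_\bs(\zeta)F_\ws(\zeta)|}{1+|\bs-\ws|}.
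\end{equation}
\end{theorem}

Let us recall how this form arises from the usual one. The characteristic polynomial is $P=K_3+K_4z_1+K_2z_2+K_1z_1z_2$, where $K_\ell=a_{\ell+1}-a_\ell$. Its zero set is parametrized by $z_1=\frac{\zeta'-a_3}{\zeta'-a_1}$, $z_2=\frac{\zeta'-a_4}{\zeta'-a_2}$. The kernel $K^{-1}_\zeta$ is a Laurent coefficient of $1/P$ on the torus through $(z_1(\zeta),z_2(\zeta))$. On this torus $P$ has two simple zeros, at $\zeta'=\zeta$ and $\zeta'=\bar\zeta$, which gives \eqref{eq:decay}. Taking the residue in $z_2$ gives the path integral, because $\dd z_1/(z_1z_2\,\partial_{z_2}P)=\dd\zeta'/((\zeta'-a_3)(\zeta'-a_4))$.

\subsection{Conserved quantities}

For a finitely supported real function $w$ on edges, let
\[
H_\zeta(w)=\log\EE_\zeta\exp\sum_ew_e\bigl(\mathbf 1_e-\PP_\zeta(e)\bigr),\qquad Q_\zeta(w)=\mathrm{Var}_\zeta\sum_ew_e\mathbf 1_e .
\]
Every vertex is covered exactly once. Hence $H_\zeta$ and $Q_\zeta$ are unchanged by \emph{gauge transformations} $w_{\bs\ws}\mapsto w_{\bs\ws}+f(\bs)-f(\ws)$, with $f$ finitely supported. To the layers $\varphi_0,\varphi_1$ we associate $w_e=-\varphi(p)-\varphi(p')$, where $p,p'$ are the two faces adjacent to $e$. The same construction applies to any two consecutive layers, after a translation of $\calL$.

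\begin{lemma}\label{lem:cons}
For every $\zeta\in\HH$, the layers $(\varphi_0,\varphi_1)$ and $(\varphi_1,\varphi_2)$ give the same value of $H_\zeta$.
\end{lemma}

\begin{proof}
On a large torus, let $Z(T)$ be the dimer partition function with weight $k_\ell/(T(p)T(p'))$ on an edge of type $\ell$. The probabilities of the four edges of a face add up to $1$, so $\sum_ew_e\PP_\zeta(e)=-\sum_p\varphi(p)$. Therefore $e^{H_\zeta}$ is the limit of $Z(T)\prod_pT(p)/Z(1)$, and it suffices to show that $Z(T)\prod_pT(p)$ is conserved.

Perform urban renewal \cite{Propp} at every face $p$ of height $0$. Let $T=T(p)$ and $T'=T(p+2e_3)$, and let $T_\ell$ be the value on the face across the edge of type $\ell$. By \eqref{eq:dkp}, the move factors out
\[
\frac{k_1k_3}{T^2T_1T_3}+\frac{k_2k_4}{T^2T_2T_4}=\frac{T'}{T\,T_1T_2T_3T_4}.
\]
The edge of type $\ell$ receives the weight of the opposite edge divided by this factor, that is
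\[
\frac{k_{\ell+2}}{T'\,T_\ell}\,(T_{\ell-1}T_\ell)\,(T_\ell T_{\ell+1}).
\]
After contracting the vertices of degree $2$, we get the square lattice with its colors exchanged, so that this edge now has type $\ell+2$. The two brackets are gauge factors attached to its endpoints. In total they contribute the fourth power of the value on each face of height $1$, which cancels the product of the terms $T_1T_2T_3T_4$. Hence the old partition function is the new one multiplied by $\prod T'/T$.
\end{proof}

\begin{lemma}\label{lem:cubic}
Let $\zeta$ range over a compact subset of $\HH$. If $\|z\|$ is small enough, then $|H_\zeta-\frac12Q_\zeta|\le C\|z\|^3$.
\end{lemma}

\begin{proof}
We first choose a gauge. Orient the edges from white to black, so that gauge transformations add gradients. The circulation of $w$ around the face $(i,j)$ is $\pm(-1)^{i+j}(y_0+y_1)(i,j)$, with $y_k=D\varphi_k$ and a global sign. By the Hodge decomposition on $\Z^2$, the squared distance from $w$ to the finitely supported gradients is
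\[
\frac1{4\pi^2}\int\frac{|\hat y_0+\hat y_1|^2}{4+2\cos\theta_1+2\cos\theta_2}\,\dd\theta\le\frac1{4\pi^2}\int\frac{|\hat y_0+\hat y_1|^2}{2+2c}\,\dd\theta\le\|z\|^2 .
\]
So it is enough to prove that $|H_\zeta(w)-\frac12Q_\zeta(w)|\le C\|w\|^3$ for all finitely supported $w$ of small norm.

By Theorem~\ref{thm:gibbs}, $\EE_\zeta\exp\sum w_e\mathbf 1_e=\det(I+B)$, where $B(e,e')=(e^{w_e}-1)K(e)K_\zeta^{-1}(\bs,\ws')$ for $e=\bs\ws$ and $e'=\bs'\ws'$. Identify edges with their midpoints, and write $\langle m\rangle=(1+|m|^2)^{1/2}$. The factors $F$ in \eqref{eq:decay} only conjugate $B$ by a diagonal matrix, up to bounded weights. Hence $|\tr B^n|\le\tr\bar B^n$, where
\[
\bar B(e,e')=C\,|w_e|^{1/2}\langle e-e'\rangle^{-1}|w_{e'}|^{1/2}.
\]
The matrix $\bar B$ is positive semidefinite, because $\langle m\rangle^{-1}$ is a mixture of Gaussians. So $\tr\bar B^n\le(\tr\bar B^3)^{n/3}$ for $n\ge3$.

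We bound $\tr\bar B^3$ by Hedberg's argument \cite{Hedberg}. Let $A_j(e)=4^{-j}\sum_{\langle e'-e\rangle\le2^{j+1}}|w_{e'}|$ for $j\ge0$, and let $w^*=\sup_jA_j$ be the maximal function. In each triangle of edges, call $e$ the corner opposite to the longest side, and split the two other sides dyadically. This gives
\[
\tr\bar B^3\le C\sum_e|w_e|\sum_{0\le i\le j}2^iA_i(e)A_j(e).
\]
We have $A_j(e)\le C\min(w^*(e),2^{-j}\|w\|)$. Splitting the inner sum at the scale $\|w\|/w^*(e)$ bounds it by $Cw^*(e)\|w\|$. The maximal inequality $\|w^*\|\le C\|w\|$ then yields $\tr\bar B^3\le C\|w\|^3$.

For small $\|w\|$ we conclude that $\log\det(I+B)=\tr B-\frac12\tr B^2+O(\|w\|^3)$. In $\tr B$ we expand $e^{w_e}-1$ to second order, and in $\tr B^2$ to first order. The errors are $O(\|w\|^3)$; for the second one this uses $\langle m\rangle^{-2}\in\ell^2$. What remains is $\sum_e\PP_\zeta(e)w_e+\frac12Q_\zeta(w)$, since
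\begin{equation}\label{eq:Q}
Q_\zeta(w)=\sum_e\PP_\zeta(e)w_e^2-\sum_{e,e'}w_ew_{e'}K(e)K(e')K_\zeta^{-1}(\bs,\ws')K_\zeta^{-1}(\bs',\ws).
\end{equation}
This proves the lemma.
\end{proof}

\subsection{The quadratic term}

A single $Q_\zeta$ is not comparable to $\|z\|^2$, but a suitable average is. Let $\mathcal G$ be the Green function of $-\Delta$ on $\HH$, and let $g(\zeta)=2\IM\zeta/(1+|\zeta|^2)$.

\begin{lemma}\label{lem:quad}
There is a positive measure $\nu$ on $\HH$, depending on $\varphi_0,\varphi_1$, such that
\[
Q_\zeta=\int\mathcal G(\zeta,\zeta')\,\dd\nu(\zeta'),\qquad\int g\,\dd\nu=\sqrt{\lambda\mu}\,\|z\|^2 .
\]
\end{lemma}

\begin{proof}
The functions $\PP_\zeta(e)$ and $K^{-1}_\zeta(\bs,\ws)$ are harmonic in $\zeta$, and the derivatives of the latter are read off from the endpoints of the integral. Differentiating \eqref{eq:Q} gives
\[
-\Delta Q_\zeta=\frac2{\pi^2}|\sigma(\zeta)|^2,\qquad\sigma(\zeta)=\sum_{e=\bs\ws}w_eK(e)F_\bs(\zeta)F_\ws(\bar\zeta).
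\]
The variance $Q_\zeta$ is nonnegative and bounded. It tends to $0$ at all boundary points except possibly $a_1,\dots,a_4$, because every edge probability tends to $0$ or $1$ there. By the Riesz decomposition and the maximum principle for bounded harmonic functions, $Q_\zeta$ is the Green potential of $\dd\nu=\frac2{\pi^2}|\sigma|^2\dd^2\zeta$.

We now express $\sigma$ through $\hat z$. Let $\mathsf P=\prod_\ell|\zeta-a_\ell|$, and set
\[
\frac{\theta_1+\theta_2}2=\vartheta_1-\vartheta_3,\qquad\frac{\theta_1-\theta_2}2=\vartheta_2-\vartheta_4,\qquad\omega=\gamma_1+\gamma_3\in(0,\pi).
\]
By \eqref{eq:sine}, $d(\theta)=-4\Lambda h^2/\mathsf P$ and $\cos\theta_2-\cos\omega=2\sin\gamma_1\sin\gamma_3=2\lambda\Lambda h^2/\mathsf P$. Thus $\cos\omega=c(\theta)$, so this $\omega$ is indeed $\omega(\theta)$. We also have
\[
(\zeta-a_1)(\zeta-a_3)(\bar\zeta-a_2)(\bar\zeta-a_4)=\mathsf Pe^{-\ii\omega},\qquad\text{whence}\qquad\mathsf P\sin\omega=2(1/b-b)\,h\,(1+|\zeta|^2).
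\]
The level lines of $\vartheta_3-\vartheta_1$ are the circular arcs joining $a_1$ to $a_3$, and those of $\vartheta_4-\vartheta_2$ join $a_2$ to $a_4$. Two such arcs meet exactly once. Hence $\zeta\mapsto\theta$ is a bijection from $\HH$ onto the half $\{d<0\}$ of the Fourier torus. Its Jacobian is
\[
2\,\Bigl|\IM\Bigl(\frac{a_3-a_1}{(\zeta-a_1)(\zeta-a_3)}\cdot\frac{a_4-a_2}{(\bar\zeta-a_2)(\bar\zeta-a_4)}\Bigr)\Bigr|=\frac{2\Lambda\sin\omega}{\mathsf P}.
\]

A point $p=(m,k)\in\calL$ equals $\sum_\ell(p\cdot\beta_\ell)\beta_\ell$, and these coefficients add up to $0$. Therefore
\[
F_{p+\beta_\ell}(\zeta)F_{p-\beta_{\ell'}}(\bar\zeta)=\frac{e^{-\ii\theta\cdot m+\ii k\omega}}{(\zeta-a_\ell)(\bar\zeta-a_{\ell'})}.
\]
Summing over the four edges of a face at height $0$ produces the factor
\begin{multline*}
\frac{a_2-a_1}{(\zeta-a_1)(\bar\zeta-a_2)}+\frac{a_3-a_2}{(\zeta-a_3)(\bar\zeta-a_2)}+\frac{a_4-a_3}{(\zeta-a_3)(\bar\zeta-a_4)}+\frac{a_1-a_4}{(\zeta-a_1)(\bar\zeta-a_4)}\\
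=\frac{a_3-a_1}{(\zeta-a_1)(\zeta-a_3)}\Bigl(\frac{\zeta-a_2}{\bar\zeta-a_2}-\frac{\zeta-a_4}{\bar\zeta-a_4}\Bigr)=-\frac{2\ii\Lambda h}{\mathsf P}\,e^{\ii\omega}.
\end{multline*}
A face at height $1$ produces the complex conjugate factor. It follows that
\[
\sigma=-\frac{2\ii\Lambda h}{\mathsf P}\bigl(\hat\varphi_1-e^{\ii\omega}\hat\varphi_0\bigr)(\theta),\qquad\text{so}\qquad|\sigma|=\frac{\sin\omega}{2h}\,|\hat z(\theta)| .
\]
Since $\varphi$ is real and supported on $\calL$, we have $|\hat z(\theta+(\pi,\pi))|=|\hat z(-\theta)|$. The two halves of the torus thus contribute equally to $\|z\|^2$, and
\[
\|z\|^2=\frac1{2\pi^2}\int_{\{d<0\}}|\hat z|^2\,\dd\theta=\frac1{\pi^2}\int_\HH\frac{4\Lambda h^2}{\mathsf P\sin\omega}\,|\sigma|^2\,\dd^2\zeta=\frac1{\sqrt{\lambda\mu}}\int g\,\dd\nu.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:energy}]
Map $\HH$ to the unit disk by $\zeta\mapsto(\zeta-\ii)/(\zeta+\ii)$, and let $\varrho$ be the radial coordinate. Then
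\[
g=\frac{1-\varrho^2}{1+\varrho^2}\ge1-\varrho,\qquad-\Delta g=\frac{8(1-\varrho^2)}{(1+\varrho^2)^3}\in[0,8].
\]
Fix $\delta'\in(0,\frac12)$. Let $\mathfrak m$ be the restriction of the measure $-\Delta g$ to $\{\varrho\le1-\delta'\}$, and let $g'$ be its Green potential. The function $g-g'$ is radial and nonnegative, vanishes at $\varrho=1$, and has derivative $O(\delta')$. Hence $0\le g-g'\le C\delta'g$.

Define $\mathcal E=2(\lambda\mu)^{-1/2}\int H_\zeta\,\dd\mathfrak m(\zeta)$. It is conserved, by Lemma~\ref{lem:cons}. Lemma~\ref{lem:quad} gives $\int Q_\zeta\,\dd\mathfrak m=\int g'\dd\nu$. Together with Lemma~\ref{lem:cubic}, this shows that for small $\|z\|$,
\[
\bigl|\mathcal E-\|z\|^2\bigr|\le C\delta'\|z\|^2+C_{\delta'}\|z\|^3 .
\]
We may assume that $\delta\le1$. Choose $\delta'$, and then $\eta$, so that the following holds: any two states of norm at most $4\eta$ with the same $\mathcal E$ have norms within a factor $1+\delta$, and $\|\Phi(z)\|\le2\|z\|$ for $\|z\|\le2\eta$. Let $\|z_0\|\le\eta$. If $\|z_k\|\le2\eta$, then $\|z_{k+1}\|\le4\eta$, so $\|z_{k+1}\|$ is within a factor $1+\delta$ of $\|z_0\|$. The claim follows by induction.

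The second copy of \eqref{eq:y} is a translate of the first and is orthogonal to it, so the theorem holds for all finite states. It extends to all states by density and by continuity of $\Phi$.
\end{proof}

\section{Stability}\label{sec:stab}

\subsection{Convexity}

Let $G_l$ be the function on $\Z^2$ with $\hat G_l=\sin(l\omega)/\sin\omega$. This is a polynomial in $c$, so $G_l$ is finitely supported. For a state $z$, with solution $y_j=\RE\Phi^j(z)$, define
\[
\psi_k(z)=\sum_{j=1}^{k-1}G_{k-j}*N(y_j).
\]
Duhamel's formula for \eqref{eq:y} reads
\begin{equation}\label{eq:duhamel}
y_k=\RE(e^{-\ii k\omega}z)+D\psi_k(z).
\end{equation}

\begin{lemma}\label{lem:convex}
For all $k\ge0$ and $m\in\Z^2$, the function $z\mapsto\psi_k(z)(m)$ is convex and nonnegative on $\ell^2$.
\end{lemma}

\begin{proof}
On finite states, Duhamel's formula for \eqref{eq:phi} shows that $\psi_k$ is $\varphi_k$ minus a linear function of $(\varphi_0,\varphi_1)$. By Theorem~\ref{thm:speyer}, $\varphi_k(m)$ is the logarithm of a sum of exponentials of affine functions of $(\varphi_0,\varphi_1)$, so it is convex. Since $z$ depends linearly on $(\varphi_0,\varphi_1)$, the function $\psi_k(\cdot)(m)$ is convex on finite states, and on $\ell^2$ by continuity. It is $O(\|z\|^2)$ at the origin by \eqref{eq:N}, and a convex function with this property is nonnegative.
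\end{proof}

\subsection{An upper bound on strips}

Let $\eta$ be given by Theorem~\ref{thm:energy} for $\delta=1$. For $X\in\R$, consider the strip
\[
\Sigma_X=\{m\in\Z^2:|\eps\,n_\alpha\cdot m-X|\le1\}.
\]

\begin{lemma}\label{lem:strip}
If $\eps$ is small, $\|z\|\le\eta$ and $k\le\tau\eps^{-3}$, then for every $X$,
\[
\sum_{m\in\Sigma_X}\psi_k(z)(m)\le C\tau(1+\tau)\,\eps^{-4}\|z\|^2 .
\]
\end{lemma}

\begin{proof}
Choose $\chi\ge0$ on $\R$, with $\chi\ge1$ on $[-1,1]$ and $\hat\chi$ smooth and supported in $[-1,1]$. Since $\psi_k\ge0$, the sum is at most $\sum_m\chi(\eps n_\alpha\cdot m-X)\psi_k(m)$. By \eqref{eq:N} and Theorem~\ref{thm:energy}, $\|N(y_j)\|_{\ell^1}\le\|z\|^2$ for all $j$. It therefore suffices to prove that, for $l\le\tau\eps^{-3}$ and $X\in\R$,
\begin{equation}\label{eq:green}
\Bigl|\sum_mG_l(m)\chi(\eps n_\alpha\cdot m+X)\Bigr|=\frac1{2\pi}\Bigl|\int\hat\chi(s)e^{\ii sX}\hat G_l(\eps sn_\alpha)\,\dd s\Bigr|\le\frac{C(1+\tau)}\eps .
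\end{equation}
Near $0$ there is an odd analytic function $\Omega(\xi)=\xi+O(\xi^3)$ with $\cos\Omega(\xi)=c(\xi n_\alpha)$. We have
\[
\hat\chi(s)\hat G_l(\eps sn_\alpha)=\frac{f_+(s)e^{\ii l\eps s}-f_-(s)e^{-\ii l\eps s}}{2\ii\eps s},\qquad
f_\pm(s)=\hat\chi(s)\,\frac{\eps s}{\sin\Omega(\eps s)}\,e^{\pm\ii l(\Omega(\eps s)-\eps s)} .
\]
The functions $f_\pm$ are supported in $[-1,1]$, and their $C^1$ norms are at most $C(1+\tau)$. For any $f$ supported in $[-1,1]$, the principal value of $\int f(s)e^{\ii sX}\dd s/s$ is bounded by $C\|f\|_{C^1}$, uniformly in $X$; one sees this by subtracting $f(0)$ on $[-1,1]$. This proves \eqref{eq:green}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stab}]
Take $\eta_1=\eta/3$. Let $z\ne z'$ be the two initial states, and set
\[
t=\frac{\|z-z'\|}{2\rho}\in(0,1],\qquad z^+=z'+\frac{z'-z}t,\qquad z^-=z+\frac{z-z'}t .
\]
Then $\|z^\pm\|\le3\rho\le\eta$. As $z'=(z+tz^+)/(1+t)$, Lemma~\ref{lem:convex} gives $\psi_k(z')-\psi_k(z)\le t\,\psi_k(z^+)$ at every site. By symmetry,
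\[
|\psi_k(z)-\psi_k(z')|\le t\bigl(\psi_k(z^+)+\psi_k(z^-)\bigr).
\]
By Lemma~\ref{lem:strip}, the sum of the left-hand side over any strip is at most $C\tau(1+\tau)\eps^{-4}\rho\,\|z-z'\|$. Since $f$ is a Schwartz function and $D$ is a second difference,
\[
|DS_\alpha^jf(m)|\le C\eps^4\bigl(1+\eps|n_\alpha\cdot m-j|\bigr)^{-2}.
\]
Summing over strips yields
\[
\bigl|\langle S_\alpha^jf,\ D\psi_k(z)-D\psi_k(z')\rangle\bigr|\le C\tau(1+\tau)\rho\,\|z-z'\| .
\]
The linear term of \eqref{eq:duhamel} contributes at most $\|S^j_\alpha f\|\,\|z-z'\|\le C\sqrt\eps\,\|z-z'\|$.
\end{proof}

\section{The KP-II limit}\label{sec:limit}

Write $S_\ell^k=S_{\alpha_\ell}^k$ and $\calR_\ell=\calR_{\alpha_\ell}$, and fix $\tau>0$. We construct approximate solutions, deduce weak convergence from Theorem~\ref{thm:stab}, and upgrade it to strong convergence by Theorem~\ref{thm:energy}.

\subsection{Approximate solutions}

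We call a real function $v(t)$ on $\R^2$ \emph{regular} if $\hat v$ is smooth in $(t,s,r)$, and supported in a compact subset of $\{s\neq0\}$ that does not depend on $t$.

\begin{lemma}\label{lem:approx}
For every $\delta>0$ there are regular $v^\ell$ such that $\|v^\ell(t)-u^\ell(t)\|\le\delta$ and $\|\calR_\ell(v^\ell)(t)\|\le\delta$ for all $t\in[0,\tau+2]$.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:bourgain} we may assume that $u=u^\ell$ belongs to $C(\R;H^2)$. Let $P$ be the Fourier projection onto $\{1/R\le|s|\le R,\ |r|\le R\}$. Then $Pu\in C^1(\R;L^2)$, and $\calR_\ell(Pu)$ is a constant multiple of $\partial_1\bigl((Pu)^2-P(u^2)\bigr)$. Since $H^2(\R^2)$ is an algebra, both this term and $Pu-u$ tend to $0$ in $L^2$ as $R\to\infty$, locally uniformly in time. On functions with spectrum in a fixed compact subset of $\{s\ne0\}$, the map $\calR_\ell$ is continuous from $C^1_tL^2$ to $C_tL^2$. So we conclude by mollifying $\widehat{Pu}$ in $(t,s,r)$.
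\end{proof}

\begin{lemma}\label{lem:consist}
For $v^\ell$ as above, let $\tilde y_k=\sum_\ell S_\ell^kv^\ell(\eps^3k)$ and $\tilde z_k=\calZ(\tilde y_k,\tilde y_{k+1})$. Then
\[
\sum_{0\le k\le(\tau+1)\eps^{-3}}\|\tilde z_{k+1}-\Phi(\tilde z_k)\|\le C\delta\sqrt\eps+o(\sqrt\eps),
\]
where $C$ depends on $\tau$ and $L$, but not on $\delta$.
\end{lemma}

\begin{proof}
The error terms in this proof may depend on the $v^\ell$. By \eqref{eq:three} and \eqref{eq:Phi}, we must estimate
\[
\frac{\tilde y_{k+1}+\tilde y_{k-1}-A\tilde y_k}{\sin\omega}-M\,N(\tilde y_k)
\]
in $\ell^2$, for $k\geq1$. We have $\|\tilde y_k\|_{\ell^\infty}=O(\eps^2)$ and $\|\tilde y_k\|=O(\sqrt\eps)$. Replacing $N(\tilde y_k)$ by $\frac{\lambda\mu}2\tilde y_k^2$ thus costs $O(\eps^4\sqrt\eps)$.

Consider first a single wave $S^kv$, and drop the index of its direction. The components of $n$ satisfy $\lambda n_1^4+\mu n_2^4=1+\lambda\mu\kappa^2$. On the spectrum of $v$, Taylor's formula gives
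\[
\cos(\eps s)-c=\eps^4s\,\varpi+O(\eps^5),\qquad\varpi=\frac{r^2}{2s}-\frac{\lambda\mu\kappa^2}{24}s^3 ,
\]
and $\ii\varpi$ is the symbol of the linear spatial part of \eqref{eq:kp}. With $t=\eps^3k$, we get
\[
e^{-\ii\eps s}\hat v(t+\eps^3)+e^{\ii\eps s}\hat v(t-\eps^3)-2c\,\hat v(t)=-2\ii\eps^4s\,(\partial_t+\ii\varpi)\hat v(t)+O(\eps^5),
\]
while $\sin\omega=\eps|s|+O(\eps^3)$. For the quadratic term, note that $(S^kv)^2=\eps^2S^k(v^2)$ for small $\eps$, and that
\[
M=-\frac{\theta_1^2-\theta_2^2}{(\lambda\theta_1^2+\mu\theta_2^2)^{1/2}}+O(|\theta|^3).
\]
The fraction is a Lipschitz function of $\theta$. Hence $M=-\eps\kappa|s|+O(\eps^2)$ uniformly for bounded $(s,r)$, in particular on the spectrum of $v^2$. Altogether, the wave contributes
\[
-2\ii\eps^3\,S^k\bigl(\sgn(s)\,\calR(v)(t)\bigr)+O(\eps^4\sqrt\eps).
\]
The sum of the norms over $k$ is at most $C\delta\sqrt\eps+O(\eps\sqrt\eps)$.

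It remains to bound the cross terms $M(S_\ell^kv^\ell\cdot S_{\ell'}^kv^{\ell'})$ for $\ell\ne\ell'$. On their spectrum $|M|=O(\eps)$. Let $n^*_\ell=(\sqrt\lambda\cos\alpha_\ell,\sqrt\mu\sin\alpha_\ell)$. Since $n_{\alpha_\ell}\cdot n_\ell^*=1$ and $n'_{\alpha_\ell}\cdot n^*_\ell=0$, we have
\[
|S^k_\ell v^\ell(m)|\le C\eps^2\bigl(1+\eps^2|m-kn_\ell^*|\bigr)^{-2}.
\]
The points $n^*_\ell$ are distinct, so at every site one of the two factors is $O(\eps^2(1+\eps^2k)^{-2})$. The cross term therefore has norm $O(\eps^3\sqrt\eps\,(1+\eps^2k)^{-2})$, whose sum over $k$ is $O(\eps\sqrt\eps)$.
\end{proof}

\subsection{Weak convergence}

Let $z_k$ be the state of $y^\eps$ at time $k$, and set
\[
\bar z_k=2\sum_\ell S_\ell^k\Pi_+u^\ell(\eps^3k),\qquad E_k=z_k-\bar z_k .
\]
By Lemma~\ref{lem:waves}(b), $\bar z_k$ is the state of $W_k^\eps$ up to $o(\sqrt\eps)$. So we know that $\|E_0\|=o(\sqrt\eps)$, and we must prove the same for $E_k$. By Theorem~\ref{thm:energy}, $\|z_k\|$ and $\|E_k\|$ are $O(\sqrt\eps)$.

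\begin{lemma}\label{lem:weak}
For every $f\in\calS$ and every $\ell$, we have $\langle S^k_\ell f,E_k\rangle=o(\eps)$, uniformly for $0\le k\le\tau\eps^{-3}$.
\end{lemma}

\begin{proof}
We begin with the real part, and prove slightly more:
\begin{equation}\label{eq:real}
\langle S^j_\ell f,\RE E_k\rangle=o(\eps)\qquad\text{uniformly for }j\in\Z,\ 0\le k\le(\tau+1)\eps^{-3}.
\end{equation}
Fix $\delta\le1$, and let $\tilde y,\tilde z$ be as in Lemma~\ref{lem:consist}. Since $v^\ell$ is regular, replacing $v^\ell(\eps^3(k+1))$ by $v^\ell(\eps^3k)$ changes $\tilde z_k$ by $O(\eps^2\sqrt\eps)$. Lemma~\ref{lem:waves}(b) then gives
\[
\|\tilde z_k-\bar z_k\|\le C\delta\sqrt\eps+o(\sqrt\eps).
\]
In particular, for small $\eps$, the states $z_0$, $\tilde z_k$ and $\Phi(\tilde z_k)$ have norm at most $C\sqrt\eps$, with $C$ independent of $\delta$. Write
\[
z_k-\tilde z_k=\Phi^k(z_0)-\Phi^k(\tilde z_0)+\sum_{l=0}^{k-1}\Bigl(\Phi^{k-1-l}(\Phi(\tilde z_l))-\Phi^{k-1-l}(\tilde z_{l+1})\Bigr).
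\]
Apply Theorem~\ref{thm:stab} to each difference, with $\rho=C\sqrt\eps$, and use Lemma~\ref{lem:consist}. We obtain
\[
|\langle S_\ell^jf,\RE(z_k-\tilde z_k)\rangle|\le C\sqrt\eps\,\Bigl(\|z_0-\tilde z_0\|+\sum_{l<k}\|\tilde z_{l+1}-\Phi(\tilde z_l)\|\Bigr)\le C\delta\eps+o(\eps).
\]
The constant does not depend on $\delta$, so \eqref{eq:real} follows.

For the imaginary part, we let the linear flow rotate it into the real part. Choose $a\in(0,1]$ such that $a|s|<\pi$ on the spectrum of $f$. Define $f'\in\calS$ by $\hat f'=\hat f/\sin(a|s|)$, and let $J=\lfloor a/\eps\rfloor$ and $\xi=S_\ell^kf'$. By \eqref{eq:Phi},
\[
z_{k+J}-e^{-\ii J\omega}z_k=\ii\sum_{l=1}^Je^{-\ii(J-l)\omega}M\,N(y_{k+l}^\eps).
\]
We have $\|M\hat\xi\|_{L^1}=O(\eps^3)$ and $\|N(y^\eps_{k+l})\|_{\ell^1}=O(\eps)$, so the pairing of this sum with $\xi$ is $O(\eps^3)$. Moreover $\bar z_{k+J}=e^{-\ii J\omega}\bar z_k+o(\sqrt\eps)$, by Lemma~\ref{lem:waves}(c) and the continuity of $u^\ell$ in time. Hence
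\[
\langle\xi,\RE E_{k+J}\rangle=\langle\cos(J\omega)\xi,\RE E_k\rangle+\langle\sin(J\omega)\xi,\IM E_k\rangle+o(\eps).
\]
Up to $o(\sqrt\eps)$ in norm, $\cos(J\omega)\xi=S_\ell^k(\cos(a|s|)f')$ and $\sin(J\omega)\xi=S_\ell^kf$. The first two pairings are thus $o(\eps)$ by \eqref{eq:real}, and therefore $\langle S^k_\ell f,\IM E_k\rangle=o(\eps)$.
\end{proof}

\subsection{Strong convergence}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
All estimates are uniform for $0\le k\le\tau\eps^{-3}$. The real and imaginary parts of $\Pi_+u^\ell(t)$, for $t\in[0,\tau]$, form a compact subset of $L^2$. They can be approximated, to any accuracy, by finitely many elements of $\calS$. Lemma~\ref{lem:weak}, Lemma~\ref{lem:waves}(a) and the bound $\|E_k\|=O(\sqrt\eps)$ then give
\[
\langle\bar z_k,E_k\rangle=o(\eps).
\]
By Lemma~\ref{lem:waves}(a) and (d), and the conservation of the $L^2$ norm by \eqref{eq:kp},
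\[
\|\bar z_k\|^2=2\sqrt{\lambda\mu}\,\eps\sum_\ell\|u^\ell(0)\|^2+o(\eps)=\|z_0\|^2+o(\eps).
\]
Since $\|z_0\|\to0$, Theorem~\ref{thm:energy} gives $\|z_k\|^2=\|z_0\|^2+o(\eps)$. We conclude that
\[
\|E_k\|^2=\|z_k\|^2-\|\bar z_k\|^2-2\RE\langle\bar z_k,E_k\rangle=o(\eps).\qedhere
\]
\end{proof}

\end{document}
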